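# Lipschitz extension and retraction for finite subsets of normed spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that extending Banach-valued Lipschitz maps from an $n$-point set can increase the Lipschitz constant by a factor $(\log n)^{2/3-o(1)}$. The previous lower bound was $\sqrt{\log n}$, and the exponent $1/2$ goes back to Johnson and Lindenstrauss (1984). We also prove that, for every nonzero normed space $X$, the best Lipschitz constant of a retraction $X(n)\to X(n-1)$ between finite subset spaces has order exactly $n$.

## 1. Introduction

For a metric space $X$, let $X(n)$ be the space of nonempty subsets with at most $n$ points, with the Hausdorff metric. Lipschitz retractions $X(n)\to X(n-1)$ were constructed for Hilbert spaces by Kovalev [K1] and for Hadamard spaces by Bačák and Kovalev [BK]. For general normed spaces, Akofor [A] obtained them for $n\le3$, and obtained retractions that are Hölder on bounded sets for all $n$. Akofor and Kovalev [AK] showed that the Lipschitz constant is at least $n-3$ in every normed or Hadamard space with more than one point.

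Recently Kovalev [K2] settled existence for all normed spaces, with constant $O(n\log n)$ for $X(n)\to X(n-1)$ and $O(n^2)$ for $X(n)\to X(k)$. His logarithm arises because he merges points in $\ell_\infty$ and must then return to the convex hull of the original $n$ points.

The cost of returning from an ambient space to the span of $n$ points is a classical quantity. Let $\mathrm{ae}(n)$ be the infimum of all $K$ with the following property: for every metric space $Z$, every $S\subset Z$ with $|S|\le n$, and every Banach space $Y$, each $1$-Lipschitz map $S\to Y$ has a $K$-Lipschitz extension to $Z$. Johnson and Lindenstrauss [JL] proved $\mathrm{ae}(n)\gtrsim\sqrt{\log n/\log\log n}$, and Johnson, Lindenstrauss and Schechtman [JLS] proved $\mathrm{ae}(n)\lesssim\log n$. To our knowledge, the best bounds until now were

$$\sqrt{\log n}\ \lesssim\ \mathrm{ae}(n)\ \lesssim\ \frac{\log n}{\log\log n},$$

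due to Naor and Rabani [NR] and to Lee and Naor [LN], respectively. Naor and Rabani call the growth of $\mathrm{ae}(n)$ a major open problem. They also explain why the linearization method of [JL] cannot go past $\sqrt{\log n}$. Our main result goes past it by a power.

**Theorem A.** *There is $c>0$ such that, for all large $n$,*

$$\mathrm{ae}(n)\ \ge\ c\,\frac{(\log n)^{2/3}}{(\log\log n)^{10}}.$$

*Moreover, there are a finite-dimensional normed space $X$ and $A\in X(n)$ such that the same lower bound holds for the Lipschitz constant of every map $X\to\operatorname{span}A$ fixing $A$ pointwise.*

We do not determine the order of $\mathrm{ae}(n)$: the gap between the exponents $2/3$ and $1$ remains open. Our second result shows that retractions between finite subset spaces avoid this cost altogether.

**Theorem B.** *For every normed space $X$ and all $1\le k<n$, there is a $28n$-Lipschitz retraction $r:X(n)\to X(k)$ with $r(A)\subset\operatorname{conv}A$. The same Lipschitz bound holds for Hadamard spaces. By [AK], the order $n$ is optimal for $k=n-1$ in each such space with more than one point.*

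**Outline for Theorem A.** Take a graph of large girth and a sparse net in it. An extension from the net with small Lipschitz constant must lose track of its position in the graph. One graph gives only $\sqrt{\log n}$, because its girth is logarithmic in its size. We stack graphs with edge lengths $1,2,4,\dots$. Level $j$ carries a slowly moving vector $\xi_j$, whose direction of motion is a random function of $\xi_{j-1}$. As a result, losing track of level $j-1$ forces losing track of level $j$. The top level is too coarse to be lost, which gives the contradiction.

As in [NR], we use graphs and a transportation-norm target. The telescoping of traces is in the spirit of Enflo [E]. Randomly twisted products of graphs were used by Schwartz and Tur [ST] for the 0-Extension problem; see also [CZ] for recent work on that problem. There, maps take values in the finite set itself, whereas we must allow arbitrary signed averages.

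Sections 2–5 prove Theorem A, and Section 6 proves Theorem B. All implied constants are absolute.

## 2. The space

Let $N$ be a sufficiently large integer, and put

$$L=\log N,\quad D=N^{10},\quad g=\frac NL,\quad \rho=\frac{\sqrt N}{L},\quad M=\frac{\rho}{L},\quad \kappa=\frac{N^{2/3}}{L^7},\quad J=\lceil\log_2N\rceil .$$

On $\mathbb R^N$ we use the normalized inner product $\langle v,w\rangle=\frac1N\sum_a v_aw_a$ and its norm $|\cdot|$. On $\mathbb R^{2N}$ we put $|(z,\theta)|^2=|z|^2+|\theta|^2$.

**The graph.** For integers $D,\ell\ge3$ there is a $D$-regular graph of girth at least $\ell$ with at most $D^\ell$ vertices [ES]. Fix a connected $D$-regular graph $G$ of girth greater than $g$, with vertex set $V$ satisfying $|V|\le e^{11N}$. Its balls of radius $2g/5$ are trees. An oriented edge $e$ has endpoint $e^+$ and reverse $\bar e$. Call a walk *short* if it has at most $g/3$ edges. Cancelling backtracks in a short walk leaves the unique geodesic between its endpoints.

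**The grid.** Let $Q$ and $Q^+$ be the sets of points of $(N^{-2}\mathbb Z)^{2N}$ whose coordinates have absolute value at most $N^{10}$ and $2N^{10}$, respectively. Let $[\,\cdot\,]$ denote coordinatewise rounding toward zero to $N^{-2}\mathbb Z$. This map is odd and moves vectors by at most $2N^{-2}$.

**A map into Hilbert space.** Let $\Gamma$ be a centered Gaussian linear functional on $\mathbb R^{2N}$ with $\mathbb E\,\Gamma(a)^2=|a|^2$. Put $\Phi(a)=\exp(\mathrm i\Gamma(a)/M)$, a unit vector of complex $L^2$, which we regard as a real Hilbert space. Then

$$(\Phi(a),\Phi(a'))=e^{-|a-a'|^2/2M^2},\qquad \|\Phi(a)-\Phi(a')\|\le\frac{|a-a'|}M, \tag{1}$$

$$\|\Phi(a+u)-\Phi(a)-\Phi(a'+u')+\Phi(a')\|\le\frac{|u-u'|}{M}+\frac{2|u|\,|a-a'|}{M^2}. \tag{2}$$

For (2), write the vector as $(\Phi(a)-\Phi(a'))(\Phi(u)-1)+\Phi(a')(\Phi(u)-\Phi(u'))$ and use $\mathbb E\,\Gamma(a)^4=3|a|^4$. Let $\mathcal H$ be the real span of $\Phi(Q^+)$.

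**Random data.** For each edge, with one orientation $e$ chosen, take a standard Gaussian vector $U_e\in\mathbb R^N$ and linear maps $P_e^j:\mathcal H\to\mathbb R^N$ for $0\le j\le J$. In an orthonormal basis of $\mathcal H$, the matrices $P^j_e$ have standard Gaussian entries. All entries are independent. Put $U_{\bar e}=-U_e$ and $P^j_{\bar e}=-P^j_e$. For a walk $\gamma$, let $U_\gamma$ and $P^j_\gamma$ be the sums over its edges.

With probability $1-o(1)$, the following hold.

**(G1)** For every short walk $\gamma$ with $m$ edges, every $j$, and every signed sum $v$ of at most four vectors of $\Phi(Q^+)$,
$$|U_\gamma|\le L\sqrt m,\qquad |P^j_\gamma v|\le L\sqrt m\,\|v\|.$$

**(G2)** For all disjoint short geodesics $\gamma,\gamma'$ of total length at least $g/100$, we have $|U_\gamma-U_{\gamma'}|>7\rho$.

Indeed, a standard Gaussian vector $p\in\mathbb R^N$ satisfies $\mathbb P(|p|>L)\le2^{N/2}e^{-NL^2/4}$ and $\mathbb P(|p|\le u)\le(Cu)^N$. In (G1) it suffices to consider geodesics, so there are $e^{O(NL)}$ conditions. In (G2) there are at most $|V|^4\le e^{44N}$ conditions, and we take $u=70/\sqrt L$.

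**The metric space.** Let $Z=(V\times Q)^{J+1}$, so that $\log|Z|\lesssim NL^2$. Write the coordinates of $x\in Z$ as $b_j(x)\in V$ and $\xi_j(x)=(z_j(x),\theta_j(x))\in Q$, for $0\le j\le J$. Put $\xi_{-1}=0$.

A *level-$j$ move* along an edge $e$ leaving $b_j$ makes the replacements

$$b_j\mapsto e^+,\qquad \xi_j\mapsto\xi_j+\big[\big(U_e,\ P^j_e\Phi(\xi_{j-1})\big)\big],$$

and changes nothing else. It is available if the new $\xi_j$ lies in $Q$. The level-$j$ move along $\bar e$ undoes it. Its *length* is $2^j$.

A *path* is a sequence of available moves, and its length is the sum of their lengths. Let $d(x,y)$ be the minimum of $N^2$ and the lengths of all paths from $x$ to $y$. This is a metric whose nonzero values lie in $[1,N^2]$.

Choose a maximal set $V_0\subset V$ with pairwise distances greater than $\kappa$, and let

$$S=\{y\in Z:\ b_0(y)\in V_0\}.$$

Call $x\in Z$ *interior* if all coordinates of all $\xi_j(x)$ have absolute value at most $N^{10}-N^2$. All but a fraction $N^{-6}$ of $Z$ is interior. Under (G1), a level-$j$ move changes $\xi_j$ by at most $2L$, hence each coordinate by at most $2L\sqrt N$. Consequently:

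$$\text{if $x$ is interior and $|\xi_j(y)-\xi_j(x)|\le3\rho$, any sequence of at most $\kappa$ level-$j$ moves from $y$ is available.} \tag{3}$$

## 3. Motion along paths

In this section we assume (G1). The first lemma is the dyadic argument behind Young's integral [Y].

**Lemma 1.** *Let $e_1\cdots e_m$ be a short walk, with $m\le T$ and $0=t_0\le\dots\le t_m\le T$. Suppose each of $v_0,\dots,v_m$ is a signed sum of at most two vectors of $\Phi(Q^+)$, and $\|v_i-v_k\|\le H|t_i-t_k|^{1/2}$. Then*

$$\Big|\sum_{i=1}^mP^j_{e_i}(v_i-v_0)\Big|\le2L^2HT.$$

*Proof.* Let $i(l)$ be $i$ rounded down to a multiple of $2^l$. Then $v_i-v_0=\sum_{l\ge0}(v_{i(l)}-v_{i(l+1)})$, and at most $2L$ values of $l$ contribute.

For fixed $l$, the summand vanishes outside the blocks $I_q=\{i\le m:(2q+1)2^l\le i<(2q+2)2^l\}$. On $I_q$ it equals $v_{(2q+1)2^l}-v_{2q2^l}$. By (G1) and Cauchy–Schwarz, the nonempty blocks contribute at most

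$$LH\sum_q|I_q|^{1/2}\big(t_{(2q+1)2^l}-t_{2q2^l}\big)^{1/2}\le LH\sqrt{mT}\le LHT.\qquad\square$$

Given a path starting at $y$ and a level $j$, we use the following notation. The level-$j$ moves follow a walk $\gamma=e_1\cdots e_m$ in $G$. Just before the $i$th of these moves, the length travelled is $2^jt_i$ and the value of $\xi_{j-1}$ is $a_i$. We put $t_0=0$ and $a_0=\xi_{j-1}(y)$. The symbol $\Delta$ denotes the change along the whole path.

**Lemma 2.** *If the path has length at most $2^jT$, where $T\le N^{2/3}$, then*

(a) $|\Delta\xi_{j-1}|\le8L\sqrt T$;

(b) $|\Delta\xi_j-(U_\gamma,P^j_\gamma\Phi(a_0))|\le17L^3T/M$;

(c) $|\Delta\xi_j|\le3L\sqrt T$.

*Proof.* We use induction on $j$. Part (a) is trivial for $j=0$. For $j\ge1$, delete all moves of level at least $j$. What remains is a path with the same effect on the lower levels. Cut it into at most three pieces, each of length at most $2^{j-1}N^{2/3}$. Part (c) at level $j-1$ and Cauchy–Schwarz give $|\Delta\xi_{j-1}|\le3L\sqrt{6T}$, proving (a).

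By (1) and part (a) applied to subpaths, Lemma 1 applies to $v_i=\Phi(a_i)$ with $H=8L/M$. Rounding contributes at most $2T/N^2$. This proves (b).

Part (c) follows from (b) and (G1), since $17L^2\sqrt T\le M$. $\square$

A path may contain very many moves of low level. The next lemma shows that those below level $j-1$ hardly affect $\theta_j$.

Let $j\ge1$, and consider a path from $y$ of length at most $2\kappa2^j$. Its *word* is the ordered list of its moves of levels $j-1$ and $j$, each recorded by its level and edge. A word has at most $4\kappa$ letters. Given $y$, each successive letter has at most $2D$ choices, so there are at most $e^{50\kappa L}$ possible words. Put $\tilde a_0=a_0$ and

$$\tilde a_i=a_0+\sum_f\big[\big(U_f,\ P^{j-1}_f\Phi(\xi_{j-2}(y))\big)\big], \tag{4}$$

where $f$ runs over the level-$(j-1)$ letters preceding the $i$th level-$j$ letter. These points lie in $Q^+$. They depend only on $y$, the word, $U$ and $P^{j-1}$.

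**Lemma 3.** *For such a path, $|\tilde a_i-a_0|\le\rho/2$ for all $i$, and*

$$\Big|\Delta\theta_j-\sum_{i=1}^mP^j_{e_i}\Phi(\tilde a_i)\Big|\le\frac1L.$$

*Proof.* Take $i<k$ and put $u=t_k-t_i\le2\kappa$. Let $\beta$ be the level-$(j-1)$ walk of the subpath between these two times, and let $\eta$ be the value of $\xi_{j-2}$ at its start. Lemma 2 at level $j-1$ gives $|\eta-\xi_{j-2}(y)|\lesssim L\sqrt\kappa$ and

$$a_k-a_i=(U_\beta,P^{j-1}_\beta\Phi(\eta))+O(L^3u/M).$$

By (4),

$$\tilde a_k-\tilde a_i=(U_\beta,P^{j-1}_\beta\Phi(\xi_{j-2}(y)))+O(u/N^2).$$

Since $\beta$ has at most $2u$ edges, (G1) and (1) yield

$$|(a_k-a_i)-(\tilde a_k-\tilde a_i)|\lesssim L^3\sqrt{\kappa u}/M.$$

Taking $i=0$ gives $|a_k-\tilde a_k|\lesssim L^3\kappa/M$ for all $k$. Together with Lemma 2(a), this proves the first assertion.

Now let $v_i=\Phi(a_i)-\Phi(\tilde a_i)$, so $v_0=0$. By (2) and Lemma 2(a),

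$$\|v_k-v_i\|\lesssim\frac{L^3\sqrt{\kappa u}}{M^2}+\frac{L\sqrt u\cdot L^3\kappa}{M^3}\lesssim\frac{L^3\sqrt{\kappa u}}{M^2}.$$

Lemma 1 gives $|\sum_iP^j_{e_i}v_i|\lesssim L^5\kappa^{3/2}/M^2=L^{-3/2}$. Finally, $\Delta\theta_j$ differs from $\sum_iP^j_{e_i}\Phi(a_i)$ only by rounding errors of total size $O(\kappa/N^2)$. $\square$

## 4. Most moves cannot be imitated

Call $(j,x,y)$, with $1\le j\le J$ and $x,y\in Z$, *admissible* if

$$b_j(x)=b_j(y),\qquad|\xi_j(x)-\xi_j(y)|\le4\rho,\qquad|\xi_{j-1}(x)-\xi_{j-1}(y)|\ge\rho.$$

These conditions do not involve the random data. For an edge $e$ leaving $b_j(x)$, put $p_e=P^j_e\Phi(\xi_{j-1}(x))$. Call $e$ *good* for the triple if

1. $\frac12\le|p_e|^2\le2$;
2. $|\langle p_e,\theta_j(x)-\theta_j(y)\rangle|\le\frac1{10}$;
3. $|\langle p_e,\theta_j(y')-\theta_j(y)\rangle|\le\frac1{10}$ for every $y'\in Z$ with $b_j(y')=e^+$ and $d(y,y')\le2\kappa2^j$.

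**Lemma 4.** *With probability $1-o(1)$, for every admissible triple all but at most $N^2$ of the $D$ edges are good.*

*Proof.* Fix a triple. Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto $\Phi(\xi_{j-1}(x))^\perp$. Condition on $U$, on all $P^i$ with $i\ne j$, and on $P^j_f\Pi$ for all edges $f$. The $D$ vectors $p_e$ remain independent standard Gaussian vectors.

For each possible word from $y$ whose points (4) lie in $Q^+$, form the vector

$$w=\sum_iP^j_{e_i}\Pi\,\Phi(\tilde a_i).$$

We do not require that the word come from an available path. Let $W$ be the set of those $w$ with $|w|\le h$, where $h=L^6\kappa/\sqrt N$. This set is determined by the conditioning, and $|W|\le e^{50\kappa L}$.

Say that $e$ *fails* if it violates condition 1 or 2, or if $|\langle p_e,w\rangle|>1/20$ for some $w\in W$. The variance of $\langle p_e,w\rangle$ is $|w|^2/N$. Since $N/\rho^2=L^2$ and $N/h^2=\kappa L^9$, the conditional probability that $e$ fails is at most

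$$2e^{-cN}+2e^{-cL^2}+2e^{50\kappa L-c\kappa L^9}\le D^{-2}.$$

Failures are conditionally independent. Hence the probability that at least $N^2$ edges fail is at most $D^{-N^2}$. There are only $e^{O(NL^2)}$ triples, so with probability $1-o(1)$ this happens for none of them.

It remains to check that, under (G1), an edge $e$ that does not fail satisfies condition 3. Take a path from $y$ to $y'$ of length at most $2\kappa2^j$, and let $w$ be the vector of its word. By Lemma 3, each $\tilde a_i$ has distance at least $\rho/2$ from $\xi_{j-1}(x)$. By (1) and (G1), inserting $\Pi$ changes the sum in Lemma 3 by at most $2\kappa Le^{-L^2/8}$. Thus $|\Delta\theta_j-w|\le2/L$.

The level-$j$ walk of the path cancels to the single edge $e$. Lemma 2(b) therefore gives

$$|\Delta\theta_j|\le L+34L^3\kappa/M\le h-1.$$

So $w\in W$, and $|\langle p_e,\Delta\theta_j\rangle|\le\frac1{20}+\frac{2\sqrt2}L\le\frac1{10}$. $\square$

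From now on, fix data satisfying (G1), (G2) and the conclusion of Lemma 4.

## 5. Proof of Theorem A

### Orientations

Call $\Omega\subset Z\times S$ *$j$-orientable* if one can assign to each $(x,y)\in\Omega$ a set $O(x,y)$ of edges leaving $b_j(x)$ so that the following hold.

**(O1)** If $x$ is interior, $O(x,y)$ omits at most $N^2+1$ of the $D$ edges.

**(O2)** Suppose $(x,y),(x',y')\in\Omega$, a level-$j$ move along $e$ takes $x$ to $x'$, and $d(y,y')\le\kappa2^j$. Then $e\notin O(x,y)$ or $\bar e\notin O(x',y')$.

Among the pairs $(x,y)\in Z\times S$ with $|\xi_j(x)-\xi_j(y)|\le3\rho$, define two sets.

- $\Omega_j^{\rm far}$ consists of those with $d_G(b_j(x),b_j(y))\ge g/10$.
- $\Omega_j^{\rm near}$ consists of those with $d_G(b_j(x),b_j(y))\le g/3$ and, if $j\ge1$, also $|\xi_{j-1}(x)-\xi_{j-1}(y)|\ge\rho$.

**Lemma 5.** *For $0\le j\le J$, both sets are $j$-orientable.*

*Proof. The far set.* Join two pairs of $\Omega_j^{\rm far}$ if they satisfy the hypothesis of (O2). In each connected component choose a root $(x_0,y_0)$. We claim that every $(x,y)$ in the component satisfies

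$$d_G(b_j(x),b_j(x_0))<g/100,\qquad d_G(b_j(y),b_j(y_0))<g/100.$$

Otherwise, follow a chain from the root until the first violation, joining consecutive $y$'s by shortest paths. The two level-$j$ walks stay in the balls of radius $g/50$ about $b_j(x_0)$ and $b_j(y_0)$. These balls are disjoint trees. So the walks cancel to disjoint geodesics $\gamma,\gamma'$ of total length at least $g/100$.

Only level-$j$ moves change $z_j$, and their increments $[U_e]$ cancel exactly along backtracks. We have $|z_j(x)-z_j(y)|\le3\rho$ at both ends of the chain. Hence $|U_\gamma-U_{\gamma'}|\le6\rho+g/N^2$, contradicting (G2). This proves the claim.

Let $O(x,y)$ omit only the first edge of the geodesic from $b_j(x)$ to $b_j(x_0)$, if there is one. In a tree, one of $e,\bar e$ points toward any given vertex, so (O2) holds.

*The near set.* Put $O(x,y)=\varnothing$ if $x$ is not interior. For interior $x$, omit the first edge of the geodesic from $b_j(x)$ to $b_j(y)$, if there is one.

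If also $j\ge1$ and $d_G(b_j(x),b_j(y))\le\kappa$, we omit further edges. Use level-$j$ moves along the geodesic to carry $y$ to a point $\hat y$ with $b_j(\hat y)=b_j(x)$. This is possible by (3). The triple $(j,x,\hat y)$ is admissible, by Lemma 2(c) and because $\xi_{j-1}(\hat y)=\xi_{j-1}(y)$. Omit all edges that are not good for it. Lemma 4 gives (O1).

Suppose (O2) fails. Then $b_j(y)$ and $b_j(y')$ lie on opposite sides of $e$ in the tree of radius $2g/5$ about $b_j(x)$. Their distance is at most $\kappa$, so

$$d_G(b_j(y),b_j(x))+1+d_G(b_j(x'),b_j(y'))\le\kappa.$$

For $j=0$ this contradicts the separation of $V_0$, since $y,y'\in S$.

For $j\ge1$, both $\hat y$ and $\hat y'$ are defined, and $d(\hat y,\hat y')\le2\kappa2^j$. The edge $e$ is good for $(j,x,\hat y)$. The edge $\bar e$ is good for $(j,x',\hat y')$, and its vector is $-p_e$. Splitting the difference along $x,\hat y,\hat y',x'$ and using conditions 2 and 3, we get

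$$|\langle p_e,\theta_j(x')-\theta_j(x)\rangle|\le3/10.$$

But $\theta_j(x')-\theta_j(x)=[p_e]$, so by condition 1 the left side is at least $\frac12-o(1)$. This is a contradiction. $\square$

### Traces

Let $Y$ be the space of signed measures on $S$ of total mass zero, with the norm $\|\nu\|=\sup\{\nu(f):\operatorname{Lip}f\le1\}$. Fix $y_*\in S$. The map $\iota(y)=\delta_y-\delta_{y_*}$ is an isometric embedding of $S$ in $Y$.

Let $F:Z\to Y$ be a $K$-Lipschitz extension of $\iota$. We will show that $K\gtrsim\kappa/L$, so we may assume $K\le N/4$. The signed measures $\mu_x=F(x)+\delta_{y_*}$ satisfy $\mu_y=\delta_y$ for $y\in S$, and

$$|\mu_x(f)-\mu_{x'}(f)|\le K\,d(x,x')\operatorname{Lip}f,\qquad|\mu_x(f)|\le N^3\|f\|_\infty. \tag{5}$$

The second bound follows from the first with $x'=y_*$, because nonzero distances lie in $[1,N^2]$. For $\psi:Z\times S\to\mathbb R$, define the trace

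$$\tau(\psi)=\frac1{|Z|}\sum_{x\in Z}\mu_x\big(\psi(x,\cdot)\big).$$

**Lemma 6.** *Let $\Omega$ be $j$-orientable. Let $\psi:Z\times S\to[0,1]$ satisfy $\operatorname{Lip}\psi(x,\cdot)\le5/(\kappa2^j)$ for all $x$. Suppose that whenever $\psi(x,y)\ne0$, the set $\Omega$ contains $(x,y)$ and every $(x',y)$ with $x'$ one level-$j$ move from $x$. Then*

$$|\tau(\psi)|\le6K/\kappa+1/N.$$

*Proof.* For each available level-$j$ move $x\to x'$ along $e$, put

$$A_{x,e}=\{y:(x,y)\in\Omega,\ e\in O(x,y)\},\qquad f_{x,e}(y)=\psi(x,y)\Big(1-\frac{d(y,A_{x,e})}{\kappa2^j}\Big)_+,$$

with $f_{x,e}=0$ if $A_{x,e}$ is empty. Then $\operatorname{Lip}f_{x,e}\le6/(\kappa2^j)$. Summing over the available level-$j$ moves from $x$, define

$$\tilde\psi(x,y)=\frac1D\sum_e\big(f_{x,e}(y)-f_{x',\bar e}(y)\big).$$

Since moves are reversible, (5) gives

$$|\tau(\tilde\psi)|=\frac1{D|Z|}\Big|\sum_{x,e}(\mu_x-\mu_{x'})(f_{x,e})\Big|\le\frac{6K}\kappa.$$

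If $(x,y)\notin\Omega$, the support hypothesis gives $\psi(x,y)=\tilde\psi(x,y)=0$. If $(x,y)\in\Omega$ and $e\in O(x,y)$, then $f_{x,e}(y)=\psi(x,y)$, while $f_{x',\bar e}(y)=0$ by (O2).

All $D$ moves are available at an interior $x$. So (O1) gives $|\psi-\tilde\psi|\le4N^2/D$ for such $x$. For other $x$ we have $|\psi-\tilde\psi|\le2$. By (5),

$$|\tau(\psi)-\tau(\tilde\psi)|\le N^3(4N^{-8}+2N^{-6})\le1/N.\qquad\square$$

### Conclusion

Let $B_j(x)=\{y\in Z:|\xi_j(y)-\xi_j(x)|\le\rho\}$, and define

$$\chi_j(x,y)=\Big(1-\frac{d(y,B_j(x))}{\kappa2^j}\Big)_+,\qquad \alpha_j(x,y)=\min\Big\{1,\Big(2-\frac{8\,d_G(b_j(x),b_j(y))}g\Big)_+\Big\}.$$

Both take values in $[0,1]$ and are $1/(\kappa2^j)$-Lipschitz in $y$. If $\chi_j(x,y)<1$, then $|\xi_j(x)-\xi_j(y)|>\rho$. If $\chi_j(x,y)>0$, then $|\xi_j(x)-\xi_j(y)|\le2\rho$, by Lemma 2(c).

Put $\chi_{-1}=0$ and $\psi_j=\chi_J\chi_{J-1}\cdots\chi_j(1-\chi_{j-1})$. Then $\psi_j$ is $4/(\kappa2^j)$-Lipschitz in $y$, and

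$$\chi_J=\sum_{j=0}^J\big(\alpha_j\psi_j+(1-\alpha_j)\psi_j\big).$$

A level-$j$ move shifts $b_j$ by one edge, shifts $\xi_j$ by at most $2L$, and fixes $\xi_{j-1}$. Thus Lemma 6 applies to $\alpha_j\psi_j$ with $\Omega_j^{\rm near}$, and to $(1-\alpha_j)\psi_j$ with $\Omega_j^{\rm far}$. Therefore

$$\tau(\chi_J)\le2(J+1)(6K/\kappa+1/N). \tag{6}$$

On the other hand, let $x$ be interior. By (3) and the maximality of $V_0$, at most $\kappa$ level-$0$ moves take $x$ to some $y\in S$. Then $\chi_J(x,y)=1$ and $\mu_y=\delta_y$. By (5),

$$\mu_x(\chi_J(x,\cdot))\ge1-K/2^J\ge3/4.$$

The non-interior points contribute at most $N^{-3}$ to $\tau(\chi_J)$ in absolute value. Hence $\tau(\chi_J)\ge1/2$, and (6) gives

$$K\gtrsim\kappa/L=N^{2/3}/(\log N)^8.$$

Given large $n$, take $N=\lfloor c'\log n/(\log\log n)^2\rfloor$ with a small absolute constant $c'$. Then $|S|\le|Z|\le n$, and the bound on $\mathrm{ae}(n)$ follows.

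For the second assertion, the unit ball of $Y$ is a polytope, so $Y$ is isometrically a subspace of some $X=\ell_\infty^m$. Let $A=\iota(S)$, whose span is $Y$. Extending each coordinate gives a $1$-Lipschitz extension $Z\to X$ of $\iota$. Composing it with any map $X\to Y$ that fixes $A$ gives an extension $F$ as above. This proves Theorem A. $\square$

## 6. Proof of Theorem B

As in [K2], we use the single-linkage hierarchy and interpolate distances linearly. The new ingredients are the weights used at a merger and an average over the cutting height.

**Construction.** Consider points $x_1,\dots,x_m\in X$, with repetitions allowed, and a pseudometric $(d_{ij})$ on the indices with $d_{ij}\ge\|x_i-x_j\|$. The *$t$-clusters* are the components of the graph with edges $\{i,j\}$ for $d_{ij}\le t$.

The center of a $0$-cluster is the common value of its points. When clusters merge at height $t>0$, the new center is the weighted average of their centers. A merging cluster $C$ has weight

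$$W_t(C)=\int_0^t\#\{u\text{-clusters meeting }C\}\,du.$$

Let $c_i(t)$ be the center of the $t$-cluster containing $i$. Let $s$ be the least height with at most $k$ clusters, and put

$$y_i=\int_1^2c_i(us)\,du.$$

For $A=\{x_1,\dots,x_m\}$, take $d_{ij}=\|x_i-x_j\|$ and set $r(A)=\{y_1,\dots,y_m\}$. This does not depend on order or repetitions, and $r(A)\subset\operatorname{conv}A$. Since $y_i$ depends only on the $s$-cluster of $i$, we have $|r(A)|\le k$. If $|A|\le k$, then $s=0$ and $r(A)=A$.

**The Lipschitz bound.** Let $A,B\in X(n)$ have Hausdorff distance $\varepsilon$. Enumerate them as $(a_i)$ and $(b_i)$, with $m=2n$ entries each, so that $\|a_i-b_i\|\le\varepsilon$. For $\sigma\in[0,1]$, apply the construction to

$$x_i=(1-\sigma)a_i+\sigma b_i,\qquad d_{ij}=(1-\sigma)\|a_i-a_j\|+\sigma\|b_i-b_j\|.$$

Primes denote derivatives in $\sigma$, so $\|x_i'\|\le\varepsilon$ and $|d_{ij}'|\le2\varepsilon$.

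Divide $[0,1]$ into finitely many closed intervals, on each of which the $d_{ij}$ can be listed in one fixed nondecreasing order. It suffices to show that $y_i$ is $14m\varepsilon$-Lipschitz on each interval.

Adding edges in that order produces a fixed binary merge tree. Each internal node $v$ has a height $h_v$ equal to one of the $d_{ij}$, and $s$ is the height of the $(m-k)$th merger. Simultaneous mergers may be performed two at a time, because their weights add. Let $c_v$ be the center of a node $v$, and let $m_v$ be its number of leaves.

Each $h_v$ is either identically zero or positive inside the interval. The points below $v$ have diameter at most $m h_v$, and $c_v$ lies in their convex hull. Likewise $\|y_i-x_i\|\le2ms$. So $c_v$ and $y_i$ are continuous up to the endpoints, and it suffices to bound derivatives inside the interval.

We claim that $\|c_v'\|\le2\varepsilon m_v$. This is clear for leaves and when $h_v\equiv0$. Otherwise, label the children of $v$ by $1$ and $2$. The weight $W_l$ of child $l$ is $h_v$ plus the heights of the internal nodes in its subtree. It is thus a sum of $m_l$ heights, so

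$$W_l\le m_lh_v,\qquad|W_l'|\le2\varepsilon m_l.$$

The merging edges form a spanning tree of the points below $v$, so $\|c_1-c_2\|\le W_1+W_2$. Put $\lambda_l=W_l/(W_1+W_2)$. The quotient rule gives

$$|\lambda_1'|\,\|c_1-c_2\|\le2\varepsilon(\lambda_2m_1+\lambda_1m_2).$$

Since $c_v=\lambda_1c_1+\lambda_2c_2$, induction yields

$$\|c_v'\|\le2\varepsilon(\lambda_1m_1+\lambda_2m_2)+2\varepsilon(\lambda_2m_1+\lambda_1m_2)=2\varepsilon m_v,$$

as claimed. We also have

$$\|c_v-c_1\|=\lambda_2\|c_1-c_2\|\le W_2\le(m_v-m_1)h_v. \tag{7}$$

If $s\equiv0$, then $y_i=x_i$. Otherwise, with $\omega(u)=\min\{1,(2-u)_+\}$,

$$y_i=x_i+\sum_v\omega(h_v/s)\,(c_v-c_{v^-}),$$

where $v$ runs over the ancestors of the leaf $i$, and $v^-$ is the child of $v$ containing $i$.

Differentiating $x_i$ and the centers gives a convex combination of their derivatives, of norm at most $2m\varepsilon$. The derivative of $\omega(h_v/s)$ vanishes when $h_v>2s$, and is at most $6\varepsilon/s$ in absolute value otherwise. By (7), outside finitely many values of $\sigma$,

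$$\|y_i'\|\le2m\varepsilon+\frac{6\varepsilon}s\cdot2s\sum_v(m_v-m_{v^-})\le14m\varepsilon.$$

Hence $r$ is $28n$-Lipschitz.

**Hadamard spaces.** Such a space has a barycenter map on finitely supported probability measures that sends $\delta_x$ to $x$ and is $1$-Lipschitz for the $1$-Wasserstein distance [S]. Embed the space by $x\mapsto\delta_x-\delta_{x_*}$ into the finitely supported measures of mass zero, with the transportation norm, and apply $r$ there. Since $r(A)\subset\operatorname{conv}A$, adding $\delta_{x_*}$ turns each output point into a probability measure. Taking barycenters gives a $28n$-Lipschitz retraction. $\square$
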